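# The variety of Jordan algebras has infinite basic rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Shirshov's basic rank problem for Jordan algebras over every field of characteristic ≠ 2. For each n, the n-generated Jordan algebras satisfy skew-symmetric identities that fail in other Jordan algebras. The main step is a structure theorem: a free Jordan algebra of finite rank is a subdirect product of the free special Jordan algebra and a PI-algebra. It also follows that, in characteristic 0, the special identities in any fixed number of variables have a finite basis.

## 1. Introduction

Let K be a field of characteristic ≠ 2. For a variety 𝒱, let 𝒱ₙ be the subvariety generated by its free algebra of rank n. The *basic rank* of 𝒱 is the least n with 𝒱ₙ = 𝒱, or infinity if there is none. In 1958 Shirshov asked for the basic ranks of the alternative, Jordan and related varieties [4, Problem 1.159].

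**Previous results.** The varieties generated by associative, Lie and special Jordan algebras have basic rank 2 (Mal'cev, Shirshov; see [3]). Shestakov [2] proved that the alternative and Malcev varieties have infinite basic rank, and strengthened the alternative case in [1]. For the variety Jord of all Jordan algebras, the speciality of two-generated algebras and Glennie's identity [8] give Jord₂ ≠ Jord₃. I know of no better lower bound, and Kuz'min and Shestakov [3] record the Jordan case as open.

Let F be the free Jordan algebra of countable rank, and let A be the free unital associative algebra on the same variables. Let π: F → A be the natural Jordan homomorphism. Its kernel S consists of the *s-identities*. Write Fₙ, Aₙ, Sₙ for the corresponding objects in n variables. A polynomial p is *essential* if π(p) ≠ 0. A Jordan algebra is *PI* if it satisfies an essential identity. Let p[J] denote the ideal of J generated by the values of p.

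The new results are as follows.

**Theorem A.** *For every n there is an essential multilinear polynomial P such that*
$$P[F_n]\cap S_n=0 .$$
*Thus Fₙ is a subdirect product of the free special Jordan algebra and a finitely generated PI-algebra.*

**Theorem B.** *For every n there is N such that all n-generated Jordan algebras satisfy*
$$\sum_{\sigma\in\mathrm{Sym}(N)}\operatorname{sgn}(\sigma)\,W_{\sigma(1)}\cdots W_{\sigma(N)}\,g=0 \tag{$*$}$$
*for every s-identity g and all products W₁, …, W_N of multiplication operators of F. For no N do all these identities hold in every Jordan algebra. Hence Jord has infinite basic rank.*

In particular, F does not embed in a finitely generated Jordan algebra.

**Corollary C.** *If char K = 0, then for every n the s-identities in n variables follow from finitely many of them.*

The case n = 3 is due to Sverchkov [9], who showed that Glennie's identity suffices there.

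**Method and credits.** We use two ideas from Shestakov's paper [1].

1. A skew-symmetric multilinear function with f(a², a, …) = 0 allows all Jordan products to be moved into one argument. Such *strongly skew-symmetric* functions therefore vanish when there are too many arguments. In §3 we use this to bound the length of associative derivations of s-identities.
2. The exceptional part of a free algebra should be annihilated by an ideal with PI quotient. For alternative algebras, the nucleus provides this ideal. We construct a Jordan substitute in §§4–5.

Section 4 also draws on Zelmanov's ideas of bounded spectra and tetrad eaters [11, 12], but uses none of his theorems. Section 6 constructs algebras violating (∗).

## 2. Preliminaries

We write a∘b for twice the usual Jordan product. Thus a² = ½a∘a, and a∘b = ab + ba in the Jordan algebra C⁺ of an associative algebra C. Put
$$V_ab=a\circ b,\qquad \{a,b,c\}=\tfrac12\big(a\circ(b\circ c)+c\circ(b\circ a)-b\circ(a\circ c)\big),\qquad U_ab=\tfrac12\{a,b,a\}.$$
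In C⁺ we have {a,b,c} = abc + cba. A *specialization* of J on a vector space W is a homomorphism J → End(W)⁺. The reversal involution of A is denoted by \*.

We use the following textbook facts [12]. The operators [V_a, V_b] are derivations, and
$$\begin{aligned}&((a\circ b)\circ c)\circ d+((b\circ d)\circ c)\circ a+((a\circ d)\circ c)\circ b\\&\qquad=(a\circ b)\circ(c\circ d)+(a\circ c)\circ(b\circ d)+(a\circ d)\circ(b\circ c).\end{aligned}\tag{1}$$
The operators V_x and U_x commute. For a polynomial φ in one variable,
$$V_{\varphi(x)}=\varphi(s)+\varphi(t),\tag{2}$$
where the symmetric polynomial on the right is evaluated at s + t = V_x, st = U_x.

An idempotent e gives the Peirce decomposition J = J₂ ⊕ J₁ ⊕ J₀, where Jᵢ = {a : e∘a = ia}. Here J₂ and J₀ are subalgebras, and
$$J_2\circ J_0=0,\qquad (J_2+J_0)\circ J_1\subseteq J_1,\qquad J_1\circ J_1\subseteq J_2+J_0 .$$
The map a ↦ V_a is a specialization of J₂ on J₁. For a ∈ J₂ and m, m′ ∈ J₁, the J₂-component of (1) at (a, m, m′, e) gives
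$$a\circ(m\circ m')_2=\big((a\circ m)\circ m'+m\circ(a\circ m')\big)_2. \tag{3}$$

We also cite four published theorems.

- **Cohn [13].** Every right ideal of Aₙ is a free right Aₙ-module.
- **Medvedev [5].** If J is a finitely generated Jordan PI-algebra, then its universal multiplicative envelope is PI and its nil radical is nilpotent. In particular, the algebra generated by the operators V_a on J is PI.
- **Razmyslov–Kemer–Braun [14].** A finitely generated associative PI-algebra satisfies a Capelli identity, hence a standard identity.
- **Vaĭs–Zelmanov [10]**, used only for Corollary C. In characteristic 0, the T-ideals containing the identities of a given finitely generated Jordan PI-algebra satisfy the ascending chain condition.

**Lemma 1.** *If a subspace X ⊆ J is invariant under all [V_a, V_b], then it generates the ideal X + X∘J + (X∘J)∘J. If I is an ideal, then so is (I∘I)∘I.*

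*Proof.* The space X₁ = X + X∘J is also invariant. So for a ∈ X, the class of V_dV_cV_b a modulo X₁ is symmetric in b, c, d. Then (1) gives 2V_dV_cV_b a ∈ X₁ + X₁∘J. The second assertion follows from (1) with a, b, c ∈ I. ∎

For a multilinear polynomial p and new variables v₁, v₂, put
$$p^{(0)}=p,\qquad p^{(1)}=p\circ v_1,\qquad p^{(2)}=(p\circ v_1)\circ v_2 .$$
By Lemma 1, their values span p[J].

## 3. Relations of bounded length

Let T be the unital tensor algebra of the *vector space* Fₙ. Let T_k be the span of the tensors of length at most k. The map π extends to an algebra epimorphism $\hat\pi:T\to A_n$. Put
$$\rho(a,b)=a\otimes b+b\otimes a-a\circ b .$$
Let Ω_k be the span of the elements uρ(a,b)v, where u, v are pure tensors of total length at most k − 2. Then $\Omega_k\subseteq T_k\cap\ker\hat\pi$ and $T_i\Omega_kT_j\subseteq\Omega_{i+j+k}$.

**Lemma 2.** $T_{n+2}\subseteq T_{n+1}+\Omega_{n+3}$.

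*Proof.* Let $f(a_1,\dots,a_{n+2})$ be the class of $a_1\otimes\dots\otimes a_{n+2}$ modulo the right side. The relations ρ make f skew-symmetric. Moreover,
$$a\otimes a^2-a^2\otimes a=\tfrac12\big(\rho(a,a)\otimes a-a\otimes\rho(a,a)\big)\in\Omega_3 .$$
Hence f(a², a, …) = f(a, a², …), and so f(a², a, …) = 0. Linearizing gives
$$f(a\circ b,\dots,c)=f(a,\dots,b\circ c)+f(b,\dots,a\circ c).$$
As in [1], apply this repeatedly to each of the first n + 1 arguments. Every value of f becomes a combination of values whose first n + 1 arguments are free generators. Two of these coincide, so f = 0. ∎

**Proposition 3.** *Let L = 2n + 5. Then* $\hat\pi(T_{n+1})=A_n$ *and* $T_{n+2}\cap\ker\hat\pi\subseteq\Omega_L$.

*Proof.* The first assertion follows from Lemma 2. For the second we use a truncation argument, similar to flat extension for moment matrices [15]. Put
$$Z=\{v\in T: T_{n+1}v\subseteq\Omega_L\}.$$
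Then $\Omega_{n+3}\subseteq Z\subseteq\Omega_L$. If $v\in Z\cap T_{n+2}$ and a ∈ Fₙ, then
$$T_{n+1}av\subseteq T_{n+2}v\subseteq T_{n+1}v+\Omega_{n+3}v\subseteq\Omega_L,$$
so av ∈ Z.

Let $W=(T_{n+2}+Z)/Z=(T_{n+1}+Z)/Z$. For $v\in T_{n+2}$ put σ(a)(v + Z) = av + Z. This is well defined by the preceding paragraph. It takes values in W because v can be chosen in $T_{n+1}$.

For $v\in T_{n+1}$ we have $\rho(a,b)v\in\Omega_{n+3}\subseteq Z$. Thus σ is a specialization. By freeness, σ = φπ for a unital homomorphism φ: Aₙ → End(W).

For $v\in T_{n+2}$ we now have $\varphi(\hat\pi(v))(1+Z)=v+Z$. So $\hat\pi(v)=0$ implies v ∈ Z ⊆ Ω_L. ∎

## 4. Ideals on which s-identities vanish

**Proposition 4.** *For every d ≥ 1 there is an essential multilinear polynomial p with the following properties.*

*(a) In any Jordan algebra J, every multilinear s-identity of degree at most d + 1 vanishes whenever one of its arguments lies in p[J].*

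*(b) For k ≤ d, j ≤ 2 and new variables a₁, …, a_k,*
$$a_1\cdots a_k\,\pi(p^{(j)})+\pi(p^{(j)})\,a_k\cdots a_1\in\pi(F).$$

Part (b) is a version of the known existence of polynomials that eat n-tads [11]. We prove both parts together. First we prove analogues for an idempotent, and then we remove the idempotent using the Nullstellensatz.

The polynomial p will have integer coefficients, and both assertions descend from an extension field. So **in this section we assume that K is algebraically closed**.

### 4.1. The case of an idempotent

**Lemma 5.** *Let e ∈ J be an idempotent. Then E = J₀ + J₁ + (J₁∘J₁)₂ is an ideal. For b ∈ E and a₁, …, a_k ∈ J₂, with k ≥ 1, the following hold.*

*(a) g(b, a₁, …, a_k) = 0 for every multilinear s-identity g.*

*(b) If J is a subalgebra of C⁺, then a₁⋯a_k b + b a_k⋯a₁ ∈ J.*

*Proof.* The Peirce rules and (3) show that E is an ideal.

(a) Write
$$g(y,a_1,\dots,a_k)=\sum c\,V_{f_1}\cdots V_{f_l}\,y,$$
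where c ∈ K and the fᵢ are monomials in the variables a₁, …, a_k. Identify the word uyv with u ⊗ v\*. Then π(g) = 0 says that
$$\sum c\,\Delta(f_1)\cdots\Delta(f_l)=0\ \text{ in }A\otimes A,\qquad \Delta(f)=\pi(f)\otimes1+1\otimes\pi(f).$$
So the corresponding operator vanishes on W ⊗ W′ whenever J₂ acts by σ ⊗ 1 + 1 ⊗ σ′ for specializations σ, σ′.

The actions of J₂ on J₀ and J₁ have this form, with W′ = K and σ′ = 0. By (3), its action on (J₁∘J₁)₂ is a quotient of such an action on J₁ ⊗ J₁. This proves (a).

(b) Put u = a₁⋯a_k and u′ = a_k⋯a₁. Both lie in eCe. If b ∈ J₀, then ub + bu′ = 0. If b ∈ J₁, then ebe = 0, and therefore
$$ub+bu'=V_{a_1}\cdots V_{a_k}b\in J_1.$$
Finally, if b = e(mm′ + m′m)e with m, m′ ∈ J₁, then
$$ub+bu'=\big((um+mu')\circ m'+m\circ(um'+m'u')\big)_2\in J. \qquad ∎$$

### 4.2. Finitely generated modules

Fix a variable x and a nonempty finite set Y of other variables. Let M_Y ⊂ F and N_Y ⊂ A be the spans of the monomials in x and Y that have degree exactly one in each y ∈ Y. The degree in x is arbitrary.

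The polynomial ring R_Y = K[α_y, β_y : y ∈ Y] acts on both spaces by the commuting substitutions
$$\alpha_y:\ y\mapsto V_xy,\qquad \beta_y:\ y\mapsto U_xy .$$
The map π: M_Y → N_Y is R_Y-linear.

**Lemma 6.** *M_Y and N_Y are finitely generated R_Y-modules.*

*Proof.* Grade by the degree in x. By the graded Nakayama lemma, it suffices to show that these spaces become finite-dimensional when we impose the relations V_x y = U_x y = 0 for all y ∈ Y.

In the associative case these relations give x²y = yx² = 0, which proves the claim.

In the Jordan case, call an element u of the quotient algebra *bounded* if xⁱ∘u = 0 for all large i. We have four facts.

- Each y ∈ Y is bounded, by (2).
- The operators $V_{x^j}$ preserve boundedness, since they commute.
- If u and v are bounded, so is u∘v. Indeed, put (a,b,c,d) = (xⁱ, xʲ, u, v) in (1) with i, j large. The only remaining term is $2x^{i+j}\circ(u\circ v)$.
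- A bounded element generates a finite-dimensional K[V_x, U_x]-module. Indeed, modulo the polynomials sⁱ + tⁱ with i ≥ k, we have $2(st)^k=(s^k+t^k)^2-(s^{2k}+t^{2k})=0$. Also $(s+t)^k$ becomes a multiple of st. So st and s + t are both nilpotent.

If |Y| ≥ 2, each monomial of M_Y is obtained by applying operators $V_{x^j}$ to an element of $M_{Y'}\circ M_{Y''}$, for some partition of Y into nonempty sets Y′, Y″. By induction on |Y|, the image of M_Y is finite-dimensional and consists of bounded elements. ∎

Let 𝔪 be a maximal ideal of R_Y. Choose λ_y, μ_y ∈ K such that α_y ≡ λ_y + μ_y and β_y ≡ λ_yμ_y modulo 𝔪.

**Lemma 7.** *Let l ≥ 1 and Λ ⊆ K. There are a unital Jordan algebra C generated by x and Y, graded by the degrees in the variables of Y, and an idempotent e ∈ C that is a polynomial in x, such that:*

1. *the kernel of M_Y → C is contained in* $\mathfrak m^lM_Y$;
2. *e∘y = i_y y, where i_y is the number of entries of (λ_y, μ_y) that lie in Λ.*

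*The same holds with C associative and N_Y in place of M_Y.*

*Proof.* In the free unital algebra on x and Y, set to zero all monomials of degree at least two in some y. Impose also
$$(V_x-\lambda_y-\mu_y)^l\,y=(U_x-\lambda_y\mu_y)^l\,y=0\qquad(y\in Y). \tag{4}$$
The quotient satisfies condition 1. It has the form K[x] ⊕ C′, where C′ is the ideal generated by Y. By Lemma 6, applied to every nonempty subset of Y, the ideal C′ is finite-dimensional.

There is a nonzero polynomial χ such that χ(x)K[x] annihilates C′. This is clear in the associative case. In the Jordan case, let 𝔟 be the annihilator of C′ in K[s+t, st]. It has finite codimension. The ring K[s,t] is free over K[s+t, st] with basis 1, s. So 𝔟K[s,t] has finite codimension and meets K[s+t, st] in 𝔟. Choose χ ≠ 0 with χ(s), χ(t) ∈ 𝔟K[s,t], and apply (2).

Replacing χ by a multiple, assume that it vanishes at all λ_y and μ_y. Put C = K[x]/(χ) ⊕ C′. By the Chinese remainder theorem there is an idempotent e = φ(x), where φ is 1 at the roots of χ in Λ and 0 at the other roots. By (2) and (4), a power of V_e − φ(λ_y) − φ(μ_y) kills y. Since V_e is diagonalizable, condition 2 follows. ∎

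### 4.3. Proof of Proposition 4

Put r = d(2d + 1) + 1, and define
$$\zeta=(\cdots(z_1\circ z_2)\cdots)\circ z_r,\qquad \delta=\prod_{i<i'}(\alpha_{z_i}-\alpha_{z_{i'}}).$$
The case k = 0 of (b) is trivial, and there are no nonzero s-identities of degree 1. Fix 1 ≤ k ≤ d and j ≤ 2. Let Y consist of a₁, …, a_k and the variables of $\zeta^{(j)}$. Consider either of the following elements h of a finitely generated R_Y-module 𝓜:

- $h=g(\zeta^{(j)},a_1,\dots,a_k)$ in 𝓜 = M_Y, where g is a multilinear s-identity;
- the class h of $a_1\cdots a_k\pi(\zeta^{(j)})+\pi(\zeta^{(j)})a_k\cdots a_1$ in 𝓜 = N_Y/π(M_Y).

**Claim.** *A power of δ annihilates h.*

Let 𝔪 be a maximal ideal not containing δ. Apply Lemma 7 with any l and with
$$\Lambda=\{\lambda_{a_i},\mu_{a_i}:1\le i\le k\}.$$
In the first case let J = C. In the second case let J be the unital Jordan subalgebra of C⁺ generated by x and Y. In both cases e ∈ J and all aᵢ lie in J₂.

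Since |Λ| ≤ 2d, there are at most d(2d + 1) < r sums of two elements of Λ. The r numbers $\lambda_{z_i}+\mu_{z_i}$ are distinct because δ ∉ 𝔪. Hence some zᵢ lies in J₀ or J₁, and so $\zeta^{(j)}$ lies in the ideal E.

Lemma 5 and condition 1 of Lemma 7 now give $h\in\mathfrak m^l\mathcal M$. In the second case we use that the Y-multilinear component of J is the image of π(M_Y).

This holds for all l. By Krull's intersection theorem, an element of 1 + 𝔪 annihilates h. Thus every maximal ideal containing the annihilator of h contains δ. The Nullstellensatz proves the claim.

There are only finitely many h to consider, since g may run through a basis. Choose one exponent ν that works for all of them, and put $p_0=\delta^\nu\zeta$. The operator δ acts only by substitutions in the zᵢ. Therefore $g(p_0^{(j)},a_1,\dots,a_k)=0$ for all the above g, j, k, and p₀ satisfies (b).

To see that p₀ is essential, identify the word $x^{i_0}z_1x^{i_1}\cdots z_rx^{i_r}$ with $t_0^{i_0}\cdots t_r^{i_r}$. The component of π(p₀) in which the zᵢ occur in this order is
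$$\prod_{i<i'}(t_{i-1}+t_i-t_{i'-1}-t_{i'})^\nu\ne0 .$$

Let p be the complete linearization of p₀ in x. It is essential in every characteristic, since distinct associative words have linearizations with disjoint supports and coefficients 1. It is a linear combination of substitution instances of p₀, so it inherits the two properties just proved. Finally, the values of $p^{(0)},p^{(1)},p^{(2)}$ span p[J], which gives (a). ∎

## 5. Proof of Theorem A

Write $\bar a=\pi(a)$. We construct a linear left inverse of π on a suitable ideal of Fₙ.

**Step 1: finitely many s-identities.** Let L = 2n + 5. Let w = w(z₁, z₂, …) be the polynomial given by Proposition 4 for d = L. Write **z** for the list of variables of $w^{(j)}$. For j ≤ 2 and 0 ≤ k ≤ L, choose a multilinear Jordan polynomial $\tau_{j,k}(a_1,\dots,a_k;\mathbf z)$ with
$$\pi(\tau_{j,k})=a_1\cdots a_k\,\pi(w^{(j)})+\pi(w^{(j)})\,a_k\cdots a_1 .$$
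Take $\tau_{j,1}=a_1\circ w^{(j)}$.

Applying π shows that the following multilinear polynomials are s-identities:
$$\tau_{j,k}(\dots,a_i,a_{i+1},\dots;\mathbf z)+\tau_{j,k}(\dots,a_{i+1},a_i,\dots;\mathbf z)-\tau_{j,k-1}(\dots,a_i\circ a_{i+1},\dots;\mathbf z) \tag{5}$$
for 1 ≤ i < k ≤ L, and
$$\tau_{j,k+1}\big(w^{(j')}(\mathbf z'),a_1,\dots,a_k;\mathbf z\big)-\tau_{j',k+1}\big(w^{(j)}(\mathbf z),a_k,\dots,a_1;\mathbf z'\big) \tag{6}$$
for 0 ≤ k ≤ n + 1.

There are finitely many of them. By Proposition 4(a), there is an essential multilinear p such that they all vanish in Fₙ whenever z₁ takes a value in D = p[Fₙ].

Call a pair t = (j, values of **z** in Fₙ) *admissible* if the value of z₁ lies in D. Let w_t be the corresponding value of $w^{(j)}$. Since D is invariant under inner derivations, Lemma 1 shows that the w_t span an ideal I of Fₙ.

**Step 2: linear maps on Aₙ.** For admissible t, the polynomials $\tau_{j,k}$ define a linear map T_L → Fₙ. By (5) it vanishes on Ω_L. By Proposition 3, its restriction to $T_{n+2}$ factors through a linear map τ_t: Aₙ → Fₙ.

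The products $\bar a_1\cdots\bar a_k$ with k ≤ n + 1 span Aₙ. So our choice of $\tau_{j,1}$ and (6) give
$$\tau_t(\bar a)=a\circ w_t,\qquad \tau_t(\bar w_{t'}u)=\tau_{t'}(\bar w_tu^*) \tag{7}$$
for all a ∈ Fₙ, u ∈ Aₙ and admissible t, t′.

**Step 3: the inverse.** Consider the left ideal $B=\sum_tA_n\bar w_t$ and the right ideal $B^*=\sum_t\bar w_tA_n$. For b′ ∈ B\* and $b=\sum_i u_i\bar w_{t_i}\in B$, put
$$\beta(b',b)=\sum_i\tau_{t_i}(b'u_i).$$
This does not depend on the expression chosen for b. Indeed, by linearity we may take $b'=\bar w_{t'}u$, and then (7) turns the sum into $\tau_{t'}(b^*u^*)$.

The map β is bilinear and satisfies β(b′u, b) = β(b′, ub). It therefore factors through $B^*\otimes_{A_n}B$. By Cohn's theorem B\* is flat, so multiplication identifies this tensor product with the subspace B\*B of Aₙ. We obtain a linear map θ: B\*B → Fₙ with
$$\theta(\bar w_{t'}\bar w_t)=\tau_t(\bar w_{t'})=w_{t'}\circ w_t .$$
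Hence θ(π(y)) = 2y for all y ∈ I∘I. In particular, (I∘I) ∩ Sₙ = 0.

The polynomial w(p, z₂, …), with p written in new variables, is multilinear and essential, and its values lie in I. Take three copies q₁, q₂, q₃ of it in disjoint variables, and put P = (q₁∘q₂)∘q₃. Then P is multilinear and essential. By Lemma 1,
$$P[F_n]\subseteq(I\circ I)\circ I\subseteq I\circ I .$$
This proves Theorem A. ∎

## 6. Exceptional algebras from Clifford modules

In this section we work over the algebraic closure $\bar K$. We construct Jordan algebras in which arbitrarily large matrix algebras act faithfully on values of s-identities.

### 6.1. A general construction

**Lemma 8.** *Let H be a subalgebra of End(W)⁺ containing the identity. Let Q: W → H be a quadratic map, with polarization Q(w,w′) = Q(w+w′) − Q(w) − Q(w′). Suppose that, for all h ∈ H and w, w′, w″ ∈ W,*

*(i) h∘Q(w) = Q(hw, w);*

*(ii) Q(w)hw = 0;*

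*(iii) Q(w)Q(w′) = 0 and Q(w, Q(w′)w″) = 0.*

*Then H ⊕ W is a Jordan algebra, with the product of H extended by h∘w = hw and w∘w′ = Q(w,w′).*

*Proof.* Linearizing (i) and (ii) gives
$$h\circ Q(w,w')=Q(hw,w')+Q(w,hw'), \tag{8}$$
$$Q(w,w')hw=-Q(w)hw'. \tag{9}$$
Apply both sides of (8) to w, and use (9) for h and for the identity. This gives
$$Q(hw,w')w=-hQ(w)w'. \tag{10}$$

Let x = h + w and q = Q(w), so that x² = h² + q + hw. We show that $[V_x,V_{x^2}]=0$.

For g ∈ H, expansion gives
$$[V_x,V_{x^2}]g=\big[h\circ(g\circ q)+Q(w,ghw)-(h\circ g)\circ q-Q(hw,gw)\big]+gqw .$$
By (i) and (8), we have h∘(g∘q) = Q(hgw,w) + Q(gw,hw) and (h∘g)∘q = Q(hgw,w) + Q(ghw,w). So the bracket vanishes. The last term vanishes by (ii).

For y ∈ W, expansion and (iii) give
$$\begin{aligned}[V_x,V_{x^2}]y={}&\big[h\circ Q(hw,y)+Q(w,h^2y)-Q(hw,hy)-h^2\circ Q(w,y)\big]\\&+\big[hqy+Q(hw,y)w\big]-\big[qhy+Q(w,y)hw\big].\end{aligned}$$
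The three brackets vanish by (8), (10) and (9), respectively. ∎

Let J be the unital hull of H ⊕ W. We evaluate in J the s-identity of Glennie [8, 12],
$$G(x,y,z)=\big\{[U_x,U_y]z,\ z,\ x\circ y\big\}-[U_x,U_y]U_z(x\circ y).$$
It is an s-identity because, in an associative algebra,
$$\{U_xU_yz,z,x\circ y\}-U_xU_yU_z(x\circ y)=xyzyxzxy+yxzxyzyx$$
is symmetric in x and y.

**Lemma 9.** *For a, b, c ∈ H and m, l ∈ W, the span of the values of G in J contains*
$$\big(abc\,Q(m)+Q(m)\,cba-Q(abcm,m)\big)\,l. \tag{11}$$

*Proof.* From the product rules, (8), and the full linearization of Q(w)w = 0, we get
$$\{h,h',w\}=hh'w,\qquad \{h,w,w'\}=Q(hw,w'),$$
$$\{w,h,w'\}=0,\qquad \{w,w',w''\}=-Q(w,w'')w'.$$
Put f = 1 − id_W, so that f∘H = 0 and f∘w = w.

Consider the component of G(f + a, b + m, c + l) that is quadratic in m and linear in each of a, b, c, l. It lies in the span of the values of G because the field is infinite. Put x = f + a, y = b + m and z = c + l. Ignoring terms quadratic in a or in b, we have
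$$U_xh=0,\qquad U_xw=aw,\qquad U_yh=bhm,\qquad U_yw=Q(bw,m)-Q(m)w .$$
Every term of [U_x, U_y] on H ⊕ W involves a. So we may replace x∘y by f∘y = m. We then need only the part Θ of [U_x, U_y] that is linear in b, namely
$$\Theta h=abhm,\qquad \Theta w=-Q(baw,m).$$
The required component is
$$\{\Theta c,l,m\}+\{\Theta l,c,m\}-\Theta\{c,m,l\}=-Q(abcm,m)l-Q(bal,m)cm-ab\,Q(cm,l)m .$$
By (9) and (10), this equals (11). ∎

### 6.2. The examples

Let k ≥ 6 be even. Let Cl_k be the Clifford algebra with generators γ₁, …, γ_k and relations γᵢγⱼ + γⱼγᵢ = −2δᵢⱼ. It is the matrix algebra of order $2^{k/2}$ over $\bar K$. Put γ₀ = 1 and Γ = span(γ₀, …, γ_k).

Let M be the left regular module of Cl_k. Give it the symmetric bilinear form in which the monomials $\gamma_{i_1}\cdots\gamma_{i_s}$, with $1\le i_1<\dots<i_s$ and s ≥ 0, are orthonormal. Then $\gamma_i^{\mathsf T}=-\gamma_i$ for i ≥ 1. Consequently,
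$$\langle\gamma_im,\gamma_jm\rangle=\delta_{ij}\langle m,m\rangle\qquad(0\le i,j\le k).$$

Define a quadratic map Π: M → End(M) by
$$\Pi(m)\,l=\langle m,m\rangle\, l-\sum_{i=0}^k\langle\gamma_im,l\rangle\,\gamma_im .$$
(Operators of this shape are familiar as Jacobi operators of the curvature tensors attached to Clifford modules.) We claim that, for a ∈ Γ,
$$\Pi(m)am=0,\qquad a^{\mathsf T}\Pi(m)+\Pi(m)a=\Pi(am,m). \tag{12}$$

The first equality follows from the orthogonality relations. The second is clear for a = 1. For a = γⱼ with j ≥ 1, write u·v for the operator l ↦ ⟨u,l⟩v + ⟨v,l⟩u. The left side is Σᵢ(γⱼγᵢm)·(γᵢm), and the right side is −Σᵢ(γᵢγⱼm)·(γᵢm). Only i = 0 and i = j contribute to the difference, which is
$$2(\gamma_jm)\cdot m-2m\cdot(\gamma_jm)=0 .$$

Now let W = M ⊕ M′, where M′ is a second copy of M. Put
$$H=\left\{\begin{pmatrix}a&0\\ \varphi&a^{\mathsf T}\end{pmatrix}: a\in\Gamma,\ \varphi\in\operatorname{End}(M)\right\},\qquad Q\begin{pmatrix}m\\m'\end{pmatrix}=\begin{pmatrix}0&0\\ \Pi(m)&0\end{pmatrix}.$$
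The space H is closed under squaring, because Γ is. Conditions (i) and (ii) of Lemma 8 are the equalities (12). Condition (iii) follows from the block form.

Let 𝒥_k be the resulting unital Jordan algebra. Regard Γ as the block diagonal part of H.

**Proposition 10.** *If* $N<2\cdot 2^{k/2}$, *then some identity (∗) fails in 𝒥_k.*

*Proof.* In (11) take a = γ₁, b = γ₂, c = γ₃, and take m = 1 and l = γ₄γ₅ in the first summand M. Put u = γ₁γ₂γ₃. The operator abc acts on M′ as −u, and cba acts on M as −u. So (11) is the element
$$-\big(u\Pi(1)+\Pi(1)u+\Pi(u,1)\big)\,l\in M'.$$
The operator Π(1) fixes all monomials of length at least two. Also Π(u,1)l = 0, since ⟨u,1⟩ = ⟨γᵢu,l⟩ = ⟨γᵢ,l⟩ = 0 for all i. Hence this element equals
$$-2\gamma_1\gamma_2\gamma_3\gamma_4\gamma_5\ne0 .$$

The values of all s-identities span an ideal of 𝒥_k. Let Z be its intersection with M′. We have just shown that Z ≠ 0. The operators $V_{\gamma_i}$, for 1 ≤ i ≤ k, preserve Z and act on it as −γᵢ. Since Cl_k is simple, their products span a copy of the matrix algebra of order $2^{k/2}$ in End(Z).

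If all the identities (∗) held, this matrix algebra would satisfy the standard identity of degree N. But matrices of order s satisfy no nonzero multilinear identity of degree less than 2s. ∎

## 7. Proofs of Theorem B and Corollary C

Fix n, take P from Theorem A, and put C = Fₙ/P[Fₙ]. This is a finitely generated Jordan PI-algebra, and the map Fₙ → C is injective on Sₙ.

**Proof of Theorem B.** The unital multiplication algebra of C is PI by Medvedev's theorem. By (1), it is generated by the finitely many operators $V_{x_i}$ and $V_{x_i\circ x_j}$. It therefore satisfies a standard identity of some degree N.

Evaluate the left side of (∗) in Fₙ. The result lies in Sₙ, because g is an s-identity and Sₙ is an ideal. Its image in C is zero, so it is zero. Thus all the identities (∗) hold in Jordₙ.

By Proposition 10, for every N one of these identities fails in 𝒥_k when k is even and large. So these algebras, regarded as K-algebras, do not belong to Jordₙ. Hence Jordₙ ≠ Jord for every n. ∎

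**Proof of Corollary C.** Let Id(C) ⊂ F be the T-ideal of identities of C. By the Vaĭs–Zelmanov theorem, there is a finite set 𝒢 ⊂ Sₙ such that Sₙ lies in the T-ideal generated by Id(C) and 𝒢. Applying the retraction F → Fₙ gives
$$S_n\subseteq P[F_n]+\sum_{g\in\mathcal G}g[F_n].$$
The last sum lies in Sₙ. Since P[Fₙ] ∩ Sₙ = 0, it equals Sₙ. ∎

**Remarks.**

1. Theorem A also shows that the nil radical of Fₙ is nilpotent. This radical lies in Sₙ because Aₙ is a domain. It therefore embeds as a nil ideal of C, and Medvedev's theorem applies. The radical is nonzero for large n [6]. It is also studied in [7], whose text I could not consult, so I claim no priority for this consequence.
2. The proof gives no explicit value of N. It shows that infinitely many of the inclusions Jordₙ ⊆ Jordₙ₊₁ are strict, but does not decide whether all of them are.
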